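\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Hp}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[The least order for a Siegel disk]{The least order of an entire function with a Siegel disk of given rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\sc Abstract}\end{center}
\begin{quote}
{\footnotesize Let $q_k$ be the denominators of the convergents of an irrational number $\alpha$. We show that, if $\log\log q_{k+1}/\log q_k$ tends to $\kappa>1$, the least order of a nonlinear entire function with an invariant Siegel disk of rotation number $\alpha$ is exactly $(\kappa+1)/2$. We also show that the Brjuno condition is not necessary for linearization among entire functions of order at most $1$ with a bounded set of singular values. This answers two questions of Geyer.}
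\end{quote}

\begin{center}{\sc Keywords}\end{center}
\begin{quote}
{\footnotesize Brjuno numbers, Siegel disks, Entire functions, Order of growth, Continued fractions.}
\end{quote}

\section{Introduction}

Put $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from the real number $x$ to $\Z$. Let $\alpha$ be irrational and let $q_0,q_1,\dots$ be the denominators of its convergents. One calls $\alpha$ a Brjuno number if
$$\sum_{k\ge0}\frac{\log q_{k+1}}{q_k}<\infty .$$
We measure the failure of this condition by
$$\kappa_k=\frac{\log\log q_{k+1}}{\log q_k}\quad(k\ge2),\qquad \kappa(\alpha)=\limsup_{k\to\infty}\kappa_k .$$
If $\alpha$ is not a Brjuno number, then $\kappa(\alpha)\ge1$. For each $\kappa\ge1$, the partial quotients $\lceil\exp q_k^\kappa\rceil$ define a non-Brjuno number with $\kappa_k\to\kappa$.

The Brjuno numbers are the points where the Brjuno function is finite, and Balazard and Martin \cite{BM} proved that they are its Lebesgue points. Their dynamical motivation is the linearization problem for holomorphic maps $f:\C\to\C$, which is our subject. Following \cite{G2}, we say that $f$ \emph{realizes} $\alpha$ if it is entire and nonlinear, and if
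$$f(h(\zeta))=h(e(\alpha)\zeta)$$
for some holomorphic germ $h(\zeta)=\zeta+O(\zeta^2)$. The origin is then the centre of a Siegel disk. The order of $f$ is $\limsup_{r\to\infty}\log\log M(r)/\log r$, where $M(r)=\max_{|z|=r}|f(z)|$.

By Brjuno's theorem \cite{Br}, a quadratic polynomial realizes each Brjuno number. No other number is realized by a quadratic polynomial (Yoccoz \cite{Y}), by any polynomial (Dudko, Luo and Zhang \cite{DLZ}), or by a function with finitely many singular values (Geyer \cite{G1}). On the other hand, Geyer \cite{G2} has shown that every irrational number is realized by some entire function. For non-Brjuno $\alpha$ his functions have infinite order, and he proves that order at least $1/2$ is needed. He also deduces from work of Cremer that the numbers realized in finite order form a meagre set. He asks whether a non-Brjuno number can be realized in finite order \cite[Question 12.1]{G2}, and whether it can be realized with a bounded set of singular values \cite[\S1.1]{G1}.

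\medskip

In this work we determine how much growth is required. Our main result is the following.

\begin{theo}\label{main}
Suppose that $\kappa_k\to\kappa$, with $1<\kappa<\infty$. The least order of an entire function realizing $\alpha$ exists and equals $(\kappa+1)/2$.
\end{theo}

It follows at once from two statements which assume no regularity of the sequence $(\kappa_k)$.

\begin{theo}\label{exist}
Let $1\le\kappa<\infty$. Every irrational $\alpha$ with $\kappa(\alpha)\le\kappa$ is realized by a transcendental entire function of order at most $(\kappa+1)/2$ whose set of singular values is bounded.
\end{theo}

The case $\kappa=1$ answers both of Geyer's questions affirmatively.

\begin{theo}\label{nec}
Suppose that $\alpha$ is realized by a function of finite order $\rho$. Put $s=\max(0,2\rho-1)$ and let $\eps>0$. For all large $k$,
\begin{align*}
(i)\quad&\kappa_k\le1+s+\eps\,;\\
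(ii)\quad&\kappa_k\le s+\eps\quad\text{or}\quad\kappa_{k+1}\le1+\eps .
\end{align*}
\end{theo}

Thus, whenever $1<\kappa(\alpha)\le\infty$, the infimum of the orders of the functions realizing $\alpha$ lies between $\kappa(\alpha)/2$ and $(\kappa(\alpha)+1)/2$. We do not determine it for every $\alpha$.

\medskip

The function of Theorem \ref{exist} is a limit of polynomials with a weakly attracting fixed point and many critical points on the boundary of the linearization disk. The difficulty is that such a critical point might lie at the end of a long thin protrusion of the disk. We prevent this by surrounding a later point of its orbit with further critical points, its guards, which are guarded in their turn.

Section \ref{gen} contains two covering lemmas. We choose the positions of the critical points in \S\ref{cf} and construct the polynomials in \S\ref{pol}. In \S\ref{loop} we introduce the notion of a loop, on which the induction of \S\ref{ind} rests. Theorem \ref{exist} is proved in \S\ref{pe}. Sections \ref{ret} and \ref{pn}, which do not depend on the construction, prove Theorem \ref{nec}. We end with open questions in \S\ref{qu}.

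Describing polynomials by the angles of their critical points on the boundary of a Siegel disk goes back to Zakeri \cite{Za} and Zhang \cite{Zh}; see also \cite{BCR}, and \cite{Ch} for attracting multipliers. The domains of \S\ref{ret}, the comparison of their conformal radii, and the counting of singular values of $f^q$ also play a central part in \cite{G1}.

We write $D(z,r)$ for an open disk, $D(r)=D(0,r)$ and $\D=D(1)$. Koebe's quarter, growth and distortion theorems (cf.\ \cite{GM}) are referred to as Koebe's theorem. The constants $c$, $C$, and those implied by $O$, $\ll$ and $\asymp$, depend only on $\alpha$ and $\kappa$ up to \S\ref{pe}. Afterwards they depend on $f$ and the fixed exponents.

\section{Generalities}\label{gen}

\subsection{Boxes}
A \emph{box} is the image of a univalent map $\varphi:\D\to\C\setminus\{0\}$. Its \emph{core} is the image of $\{|\zeta|\le3/4\}$. By Koebe's theorem, a box whose core has diameter $t$ contains the disk of radius $ct$ about every point of the core. The same holds after applying a branch of the logarithm.

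A set is \emph{covered} by boxes if it lies in the union of their cores. It is covered by disks if it lies in the union of the concentric disks of half the radius. A family has \emph{bounded overlap} if each point belongs to $O(1)$ of its members.

\begin{lem}\label{sep}
Let $\gamma_\nu$ be finitely many Jordan curves, $\gamma_\nu$ being covered by $m_\nu$ boxes, and suppose that the family of all these boxes has bounded overlap. If a nondegenerate continuum $E$ lies inside every $\gamma_\nu$ and a point $y$ lies outside every $\gamma_\nu$, then
$$\sum_\nu\frac1{m_\nu}\ll\Big(1+\frac{\dist(y,E)}{\diam E}\Big)^2 .$$
\end{lem}

\begin{proof}
Assume $\diam E=1$. Let $p\in E$ be nearest to $y$, and put $r=|y-p|$. The curve $\gamma_\nu$ meets $[p,y]$ and has diameter at least $1$. It therefore contains an arc of diameter at least $1/2$ in $D(p,r+1)$. The diameters $t_j$ of the cores meeting this arc satisfy $\sum\min(1,t_j)\ge1/2$. The parts of the corresponding boxes in $D(p,r+2)$ have total area
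$$\gg\sum_j\min(1,t_j)^2\gg1/m_\nu .$$
It remains to sum over $\nu$.
\end{proof}

\subsection{Arches}
Fix $\delta\ge0$. The \emph{arch} over a real interval $[u,v]$, raised by $\delta$, consists of $[u,u+i\delta]$, $[v,v+i\delta]$ and the upper semicircle joining their tops. Its radius is $(v-u)/2$. A point is \emph{under} the arch if it belongs to the domain bounded by the arch and $[u,v]$. The \emph{height} of a point is its imaginary part.

Consider finitely many intervals $[u_\nu,v_\nu]$, totally ordered by inclusion. They form a \emph{nest with widths} $w_\nu>0$ if consecutive widths are comparable and every interval of the family larger than $[u_\nu,v_\nu]$ contains $[u_\nu-w_\nu,v_\nu+w_\nu]$. Let $r_\nu$ be the radii of their arches. The \emph{band} of the $\nu$-th arch is the open upper half-annulus concentric with its semicircle, with radii $r_\nu$ and $r_\nu+w_\nu$. The bands are pairwise disjoint.

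\begin{lem}\label{arch}
Let $\delta'>0$ with $\delta\le\delta'\le\min w_\nu$. The part of the $\nu$-th arch of height at least $\delta'$ can be covered by
$$O\big(1+r_\nu/w_\nu+\log(w_\nu/\delta')\big)$$
disks, each of radius at most a tenth of the height of its centre, in such a way that the family of all the disks has bounded overlap. For $L\ge1$, only $O(L+\log(w_\nu/\delta'))$ of them are needed up to height $Lw_\nu$.
\end{lem}

\begin{proof}
Take disks centred on the arch, of radius $c\min(w_\nu,\text{height})$, spaced in proportion to their radii. Height on the semicircle is at least a constant times the arc length to the nearer end, which gives the counts. The semicircles $\nu$ and $\nu'$ are at distance $\gg\max(w_\nu,w_{\nu'})$, so their disks are disjoint if $c$ is small.
\end{proof}

\section{Continued fractions}\label{cf}

If $q=q_k\ge2$ is a denominator, we write $q^+=q_{k+1}$. We recall that
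\begin{equation}\label{cf1}
\|q\alpha\|<\frac1{q^+},\qquad\|j\alpha\|\ge\frac1{2q}\quad(0<|j|<q).
\end{equation}
Comparing $\alpha$ with its convergent of denominator $q$ also gives
\begin{equation}\label{cf2}
\min_{0\le j\le q-2}\|\theta+j\alpha\|\le2/q\qquad(\theta\in\R).
\end{equation}

\subsection{Choice of the scales}
Until the end of \S\ref{pe} we assume the hypotheses of Theorem \ref{exist}. Fix a concave function $b$ on $[0,\infty)$, with slopes at least $\kappa$, such that $b(a)\sim\kappa a$ at infinity and
$$\log\log q^++\sqrt{\log q}\le b(\log q)$$
for all denominators $q\ge2$. An infimum of suitable affine functions with slopes decreasing to $\kappa$ has these properties.

Fix a large denominator $Q_0$, and let $Q^*\ge Q_0$ be a denominator which will tend to infinity. Starting from $Q^*$, pass repeatedly from $Q$ to the largest denominator not exceeding $Q^{1/10}$, as long as it is at least $Q_0$. Write the resulting sequence as $Q_1<\dots<Q_N=Q^*$. Put $Q_{N+1}=Q_N^{10}$ and, for $1\le n\le N$,
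$$L_n=\log Q_{n+1},\qquad\sigma_n=\frac1{L_n\log Q_n},\qquad\delta_n=Q_{n+1}^{-6}.$$
Since $Q_{n+1}\le(Q_n^+)^{10}$, we have
\begin{equation}\label{scales}
Q_1<Q_0^{10},\quad Q_{n+1}\ge Q_n^{10},\quad L_n\le10\exp\big(b(\log Q_n)-\sqrt{\log Q_n}\big).
\end{equation}
In statements about the index $n$, the symbol $o(1)$ denotes a quantity tending to $0$ as $Q_n\to\infty$, uniformly in all other data. We take $Q_0$ large enough for the inequalities below.

\subsection{Choice of the angles}
We construct finite sets $\Theta_1,\dots,\Theta_N\subset\R/\Z$, with union $\Theta$. The elements of $\Theta_n$ are the angles of \emph{level} $n$. They come in pairs, and each has an integer weight $\mu_\theta\ge1$. Put $\Theta_{\le n}=\Theta_1\cup\dots\cup\Theta_n$.

For $\theta\in\Theta_n$ with $n<N$, let $t(\theta)$ be the least $t\ge0$ such that $\|\theta+t\alpha\|\le2/Q_{n+1}$. Put $\xi(\theta)=\theta+t(\theta)\alpha$, and let $I(\theta)$ be the closed arc of centre $\xi(\theta)$ and radius $2Q_{n+1}^{-5}$.

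The angles of level $n$ are obtained by moving each of the following points by at most $Q_{n+1}^{-2}$.

\smallskip
$\bullet$ \emph{Guards} (if $n\ge2$). For $\theta\in\Theta_{n-1}$ and each integer $\nu$ with $L_n\le\nu\le1/\sigma_n$, take the pair $\xi(\theta)\pm\nu\sigma_nQ_n^{-5}$, with weight $1$. These are the guards of $\theta$ of rank $\nu$.

\smallskip
$\bullet$ \emph{Pillars}. Let $a$ run over an arithmetic progression of step $\sigma_n$ in $[\log Q_n+1,\log Q_{n+1}-2]$. Take the pair $\pm e^{-a}$, with weight $\lceil\sigma_ne^{b(a)}\rceil$. Omit it if one of its points is within $3Q_n^{-5}$ of some $\xi(\theta)$ with $\theta\in\Theta_{n-1}$. We call $a$ the parameter of the pair.

\begin{prop}\label{angles}
The choices can be made so that at most $1/\sigma_n$ pairs of level $n$ are omitted, and so that the following hold.

$(i)$ If $\theta,\theta'\in\{0\}\cup\Theta_{\le n}$ are distinct and $|j|\le Q_{n+1}$, then $\|\theta-\theta'+j\alpha\|\ge Q_{n+1}^{-4}$.

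$(ii)$ If $\theta\in\Theta$ and $1\le j<Q_n$, then $\|\theta+j\alpha\|\ge Q_{n+1}^{-4}$.

$(iii)$ Let $\theta\in\Theta_n$, $n<N$. Then $1\le t(\theta)\le Q_{n+1}-2$. If $\theta'\in\Theta$, $0\le j\le t(\theta)$ and $\theta'+j\alpha\in I(\theta)$, then either $(\theta',j)=(\theta,t(\theta))$, or $j=0$ and $\theta'$ is a guard of $\theta$.

$(iv)$ Two pillars of level $n$ and parameter $a$ bound an open arc not containing $0$. The total weight of the angles in this arc is at most $(2/\kappa+o(1))e^{b(a)}$.
\end{prop}

\begin{proof}
Whatever the choices, $1+|\Theta_{\le n}|\le L_n^4(1+|\Theta_{\le n-1}|)$. Since $n\le\log L_n$, it follows that
\begin{equation}\label{count}
1+|\Theta_{\le n}|\le\exp(4\log^2L_n).
\end{equation}
Suppose the levels below $n$ have been chosen subject to $(i)$. For $\theta\in\Theta_{n-1}$ we have $\|\xi(\theta)\|\ge Q_n^{-4}$. The forbidden values of $a$ therefore have measure $O(|\Theta_{n-1}|/Q_n)$, which is at most $1$. Averaging over translates of the progression, we find one with at most $1/\sigma_n$ omissions.

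Now choose the angles of level $n$ one at a time. We require each to satisfy $(i)$ with respect to $0$ and the angles already chosen, for all indices $m\ge n$ in place of $n$. This excludes a set of measure $\ll\exp(4\log^2L_n)\sum_{m\ge n}Q_{m+1}^{-3}$, which is less than $Q_{n+1}^{-2}$. This proves $(i)$. We also have
\begin{equation}\label{size}
3/Q_{n+1}<\|\theta\|\le3/Q_n\qquad(\theta\in\Theta_n),
\end{equation}
and $\|\theta\|\le1/Q_n$ for pillars. Point $(ii)$ follows from $(i)$ if $\theta\in\Theta_{\le n}$, and from \eqref{cf1} and \eqref{size} otherwise.

For $(iii)$, put $Q=Q_{n+1}$ and $t=t(\theta)$. The bounds on $t$ follow from \eqref{size} and \eqref{cf2}. If $\theta'\in\Theta_{\le n}$, use $(i)$ or \eqref{cf1}. If $\theta'$ is a guard of $\theta''\in\Theta_n$, then $\theta'+j\alpha-\xi(\theta)$ is within $2Q^{-5}$ of
$$\theta''-\theta+(t(\theta'')+j-t)\alpha .$$
This is at distance at least $Q^{-4}$ from $\Z$, unless $\theta''=\theta$ and $j=0$.

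In the remaining cases $\|\theta'\|\le1/Q$. If $j\ge1$, the minimality of $t$ gives $\|\theta+(t-j)\alpha\|>2/Q$, which suffices. If $j=0$, the pillars of level $n+1$ avoid $I(\theta)$ by construction. Angles of higher level satisfy $\|\theta'\|\le3Q^{-10}$, whereas $\|\xi(\theta)\|\ge Q^{-4}$.

Finally, the arc in $(iv)$ contains only pillars of smaller parameter and guards of level at most $n$. Before rounding, the pillars have total weight at most
$$2\int_0^{a+\sigma_n}e^{b(x)}dx\le\frac2\kappa e^{b(a+\sigma_n)}=(2/\kappa+o(1))e^{b(a)}.$$
The guards and the rounding contribute $\ll(|\Theta_{\le n-1}|+a-\log Q_n)/\sigma_n$. This is $o(e^{b(a)})$ by \eqref{scales} and \eqref{count}.
\end{proof}

\section{Polynomials with prescribed critical points}\label{pol}

Put $\eps=Q_{N+1}^{-5}$, $\tau=\alpha+i\eps$ and $\lambda=e(\tau)$. Let $\D'$ be the unit disk slit radially from each point $\lambda e(\theta)$, $\theta\in\Theta$, to the unit circle. Put $\Hp'=\{x:e(x)\in\D'\}$.

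\begin{prop}\label{poly}
There are a polynomial $f$ of degree $d=1+\sum\mu_\theta$ and a homeomorphism $h$ of $\C$, holomorphic in $\D$ with $h(0)=0$ and $h'(0)=1$, such that the following hold for $H(x)=h(e(x))$.

$(i)$ We have $f(H(x))=H(x+\tau)$ for $\Im x\ge0$.

$(ii)$ The points $z_\theta=H(\theta)$, $\theta\in\Theta$, are simple critical points of $f$. All other critical points are zeros of $f$.

$(iii)$ The set $f^{-1}(h(\D'))$ has one component containing $h(\D)$, which is mapped bijectively. The others are indexed by $\Theta$. The component $B_\theta$ is mapped with degree $\mu_\theta$ and contains a single zero of $f$. A lift of $h([0,\lambda e(\theta)])$ joins this zero to $z_\theta$ in $B_\theta\cup\{z_\theta\}$.
\end{prop}

\begin{proof}
Slit a sphere along the rays from the points $\lambda e(\theta)$ to $\infty$. Along the slit of index $\theta$, glue crosswise the Riemann surface of $w^{1/\mu_\theta}$, slit along one lift of the same ray. The result is a sphere, and its projection has a single pole. We obtain a polynomial $P$ with the required ramification. Let $g$ be the branch of $P^{-1}$ given by the first sheet, normalized by $g(0)=0$.

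The domain $g(\lambda\D)$ has a piecewise smooth Jordan boundary whose corners are right angles, so it is a quasidisk. Its closure lies in the analytic Jordan domain $P^{-1}(\D)$. Hence there is a quasiconformal homeomorphism $\chi$ of $\C$ which equals $g(\lambda z)$ on $\overline\D$ and maps $\{|z|>2\}$ conformally onto $\{|P|>1\}$.

The map $F=P\circ\chi$ equals $\lambda z$ on $\overline\D$. It is holomorphic off the annulus $1\le|z|\le2$, whose interior it maps into $\D$. Pull back the standard conformal structure of $\D$ by the iterates of $F$, and keep the standard structure at points which never enter $\D$. This gives an invariant structure of bounded dilatation, since an orbit visits the open annulus at most once. Let $h$ be its normalized straightening map, given by the measurable Riemann mapping theorem, and put $f=h\circ F\circ h^{-1}$.
\end{proof}

Put $v_\theta=f(z_\theta)$. The \emph{legs} are the arcs
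$$\Lambda(\theta,j)=\{0\}\cup\{H(\theta+j\tau+iy):y\ge0\}\qquad(\theta\in\Theta,\ j\ge0).$$
Thus $\Lambda(\theta,j)$ joins $0$ to $f^j(z_\theta)$, and $f$ maps it onto $\Lambda(\theta,j+1)$. The \emph{tip} of $\theta\in\Theta_n$ is the arc $\{H(\theta+\tau+iy):0\le y\le\delta_n\}$.

\section{The notion of a loop}\label{loop}

\subsection{Two hypotheses}
In this section we fix $n$ and assume the following properties. They are proved for every $n$ in \S\ref{ind}.

\smallskip
$(A_n)$ For each $\theta\in\Theta_n$, the diameter of the tip of $\theta$ is at most a quarter of the distance from $v_\theta$ to $\{0\}\cup\{v_{\theta'}:\theta'\in\Theta,\ \theta'\ne\theta\}$.

\smallskip
$(B_n)$ There are a number $T_n\le Q_{n+1}^{16}$ and an arc $\Gamma_n$ in $\Hp'$, from $i\infty$ to a point $x_n$, such that:

$\bullet$ the disk $D(T_n)$ contains $H(\{\Im x\ge\delta_n+\eps\})$ and all the legs $\Lambda(\theta,j)$ with $\theta\in\Theta$, $1\le j<Q_n$;

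$\bullet$ $|H(x_n)|=T_n$, and $|H|<T_n$ on the rest of $\Gamma_n$;

$\bullet$ $\Gamma_n$ avoids the lines $\Re x\in\Theta+\alpha$ and is vertical above height $1$; below that height its length for $|dx|/\dist(x,\partial\Hp')$ is $O(L_n)$.

\subsection{Definition}
Put $U=f^{-1}(D(T_n))$. All critical values of $f$ lie in $D(T_n)$. Therefore $U$ is a Jordan domain, and there is a holomorphic covering $\Psi$ of $\C\setminus U$ by the closed upper half-plane, of period $d$, with
$$f(\Psi(y))=H(x_n)e(-y).$$
We call the $d$ points of $\Psi(\Z)$ the \emph{ends}.

The arc $\{0\}\cup H(\Gamma_n)$ has $d$ lifts, each joining a zero of $f$ to an end. One starts at $0$, and $\mu_\theta$ of them lie in $B_\theta$. Join $0$ to $z_\theta$ by $\Lambda(\theta,0)$, and $z_\theta$ to the zero in $B_\theta$ as in Proposition \ref{poly}$(iii)$. All these arcs form a tree, which lies in $U$ apart from the ends. Consequently the ends in $B_\theta$ form a consecutive block on $\partial U$, and the blocks follow the cyclic order of $\Theta$.

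Consider a pair of level $n$, represented by numbers $0<\theta'<\theta''<1$. Its \emph{inner arch} is raised by $\delta_n$. It stands over $[\theta',\theta'']$ for guards, and over $[\theta''-1,\theta']$ for pillars. The counterclockwise arc of $\partial U$ from the last end in $B_{\theta'}$ to the first end in $B_{\theta''}$ has the form $\Psi([u,v])$. The \emph{outer arch} stands over $[u,v]$ and is not raised.

The \emph{loop} of the pair consists of the image of the inner arch under $H$, the image of the outer arch under $\Psi$, and the two paths of the tree from $z_{\theta'}$ and $z_{\theta''}$ to the two chosen ends. It is a Jordan curve.

A \emph{family} consists either of all pairs of pillars of level $n$, or of all pairs of guards of one angle of level $n-1$. The loops of a family are disjoint. Its inner intervals form a nest. So do its outer intervals, when lifted consistently. By Proposition \ref{angles}, the widths $w$ and the radii $r$ can be taken as follows:
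\begin{equation}\label{table}
\begin{array}{l|l|l}
&\text{guards of rank }\nu&\text{pillars of parameter }a\\ \hline
\text{inner}&w=\sigma_nQ_n^{-5}/2&w=\sigma_ne^{-a}\\
&r/w\ll\nu&r/w\le(1+o(1))/\sigma_n\\ \hline
\text{outer}&w=1&w=\lceil\sigma_ne^{b(a)}\rceil\\
&r/w\ll\nu&r/w\le(1+o(1))/(\kappa\sigma_n)
\end{array}
\end{equation}
Indeed, $v-u$ exceeds the total weight in $(\theta',\theta'')$ by at most $2$. For guards, this interval contains only guards of the same family. For pillars, the bound on omissions makes consecutive widths comparable.

The \emph{high part} of an arch is its part of height at least $L_nw$.

\subsection{Properties}
Let $Z_n$ be the union of $H(\{\Im x\ge\delta_n\})$ and the legs $\Lambda(\theta,j)$ with $1\le j\le Q_n-2$. By $(B_n)$ we have $Z_n\subset U$. We say that $H(x)$ is under an inner arch if some integer translate of $x$ is. The point $0$ is under none.

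\begin{prop}\label{loops}
Assume $(A_n)$ and $(B_n)$.

$(i)$ A point of $Z_n$ not on a guard loop is inside it if and only if it is under the inner arch. A point of $Z_n$ not on a pillar loop is inside it if and only if it is not under the inner arch.

$(ii)$ The loops of a family can be covered by boxes with bounded overlap, using $O(\nu)$ boxes for a guard loop of rank $\nu$ and $O(1/\sigma_n)$ for a pillar loop. Apart from the images of its two high parts, each loop needs only $O(L_n)$ boxes.

$(iii)$ On a pillar loop of parameter $a$ we have $\log|f|\le Ce^{b(a)}$.
\end{prop}

\begin{proof}
$(i)$ The part of the loop in $\overline U$ is a crosscut of $U$. Orient it from $B_{\theta'}$ to $B_{\theta''}$. The inside of the loop meets $U$ in the component adjacent to $\Psi([u,v])$, which lies on the right of the crosscut. The set $Z_n$ meets the crosscut only along the image of the inner arch. This image divides $Z_n$ into two connected sets, one adjacent to each of its sides. The one on the right faces the counterclockwise arc of $\partial h(\D)$ from $z_{\theta'}$ to $z_{\theta''}$. It is the set under the arch for guards, and the other set for pillars.

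$(ii)$ We use four kinds of boxes. Let $\theta$ be one of $\theta',\theta''$.

\emph{At the critical point.} Let $r_\theta$ be half the distance occurring in $(A_n)$. The component of $f^{-1}(D(v_\theta,r_\theta))$ containing $z_\theta$ is a box $\varphi(\D)$, with $f(\varphi(\zeta))=v_\theta+r_\theta\zeta^2$. Its core contains both lifts of the tip issuing from $z_\theta$, since $2^{-1/2}<3/4$. In particular it covers the image of the vertical side of the inner arch at $\theta$. These boxes are disjoint for different $\theta$.

\emph{In $B_\theta$.} The segment $\theta+\alpha+i[\eps+\delta_n,1]$ is covered by $O(L_n)$ Whitney disks of $\{\Im x>\eps\}$. The part of $\Gamma_n$ below height $1$ is covered by $O(L_n)$ Whitney disks of $\Hp'$, one of them centred at $x_n$. The images of these disks under $H$ lift univalently to boxes in $B_\theta$.

For the rest of the path, use the conformal coordinate $(h^{-1}\circ f)^{1/\mu_\theta}$, whose image contains $D(|\lambda|^{1/\mu_\theta})$. What remains consists of two radii of $D(e^{-2\pi/\mu_\theta})$. They require $O(1+\log\mu_\theta)=O(L_n)$ Whitney disks. The overlap is bounded in each $B_\theta$, and the $B_\theta$ are disjoint.

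\emph{Along the inner arch.} Apply $H$ to the disks of Lemma \ref{arch}, with $\delta'=\delta_n$.

\emph{Along the outer arch.} We have $\dist(x_n,\partial\Hp')\ge e^{-CL_n}$. By Koebe's theorem, the core of the box at either end is mapped by $f$ over a disk of radius $e^{-CL_n}$ about $H(x_n)$. Since $T_n\le e^{16L_n}$, these two cores cover the image of the outer arch up to a height $\delta'=e^{-CL_n}$. For the rest, apply $\Psi$ to the disks of Lemma \ref{arch}.

The maps $H$ and $\Psi$ are injective modulo their periods, so each kind of box has bounded overlap. The counts follow from \eqref{table}, because $L_n\le\nu$ and $L_n\le1/\sigma_n$.

$(iii)$ We have $\log|f|\le\log T_n+2\pi r$ on the loop, where $r$ is the outer radius. Now use \eqref{scales} and Proposition \ref{angles}$(iv)$.
\end{proof}

\section{Descending induction on the level}\label{ind}

\begin{prop}
The properties $(A_n)$ and $(B_n)$ hold for $1\le n\le N$.
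\end{prop}

The implied constant in $(B_n)$ will be absolute, so the constants of Proposition \ref{loops} do not deteriorate during the induction.

\subsection{The case $n=N$}
The angles are at mutual distance at least $Q_{N+1}\eps$. Thus $H$ is univalent on $D(\theta+\tau,\eps)$, where it omits $0$ and all $v_{\theta'}$ with $\theta'\ne\theta$. Since $\delta_N=\eps/Q_{N+1}$, Koebe's theorem gives $(A_N)$.

Let $T$ be the maximum of $|H|$ on $\{\Im x\ge\eps\}$. By Schwarz's lemma there is a point $x'$ of height $\eps/2$ with $|H(x')|\ge e^{\pi\eps}T$. At this height $|H'/H|\ll1/\eps$. We can therefore move $x'$ horizontally by at most $\eps^3$ to a point $x''$ with $|H(x'')|>T$, at distance at least $\eps^3$ from the lines $\Re x\in\Theta+\alpha$.

From $x''$, go horizontally a distance $\eps$ away from the nearest of these lines, and then vertically to $i\infty$. Below height $1$ this path has length $O(\log(1/\eps))=O(L_N)$ in the metric of $(B_N)$. Put $T_N=|H(x'')|$, which is $\ll\eps^{-2}$ by Koebe's theorem. Let $\Gamma_N$ be the reversed path, stopped when $|H|$ first equals $T_N$. This proves $(B_N)$.

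\subsection{The case $n<N$}
Put $Q=Q_{n+1}$ and assume $(A_{n+1})$ and $(B_{n+1})$. We apply Proposition \ref{loops} at level $n+1$.

\smallskip
\emph{Proof of $(B_n)$.} Let $E$ be the union of $H(\{\Im x\ge\delta_n\})$ and the legs $\Lambda(\theta,j)$ with $1\le j<Q_n$. It is a continuum containing $0$. Put $y=H(iQ^{-8})$. Both $E$ and $y$ lie in $Z_{n+1}$.

Consider the pillar loops with $7\log Q\le a\le8\log Q-1$. There are $\gg(\log Q)/\sigma_{n+1}$ of them. The point $y$ is under their inner arches, whereas no point of $E$ is on or under them, by Proposition \ref{angles}$(ii)$. So $E$ is inside these loops and $y$ is outside. Lemma \ref{sep} gives
$$\big(1+\dist(y,E)/\diam E\big)^2\gg\log Q .$$
Hence $E\subset D(|y|)$.

Put $T_n=|y|$; Koebe's theorem gives $T_n\le Q^{16}$. Let $\Gamma_n$ descend the imaginary axis until $|H|$ first equals $T_n$. It ends at height at least $Q^{-8}\ge2\eps$, and it avoids the forbidden lines by Proposition \ref{angles}$(ii)$. This proves $(B_n)$.

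\smallskip
\emph{Proof of $(A_n)$.} Let $\theta\in\Theta_n$ and $t=t(\theta)$. The image of the tip under $f^{t-1}$ is
$$E=H\big(\xi(\theta)+i[t\eps,t\eps+\delta_n]\big)\subset Z_{n+1}.$$
We have $t\eps+\delta_n\le2Q^{-6}$, while the inner arches of the guards of $\theta$ have radius at least $Q^{-5}/(2\log Q)$. Thus $E$ is inside all their loops. By Proposition \ref{angles}$(iii)$, the subset
$$S=\{0\}\cup\{f^j(z_{\theta'}):\theta'\in\Theta,\ 1\le j\le t,\ (\theta',j)\ne(\theta,t)\}$$
of $Z_{n+1}$ is outside all of them. The sum of $1/\nu$ over the ranks is $\gg\log\log Q$. By Lemma \ref{sep}, the disk $V=D(f^t(z_\theta),K\diam E)$ avoids $S$, where $K$ is as large as we wish if $Q_0$ is large.

The set $S$ contains all critical values of $f^{t-1}$. So $f^{t-1}$ has a univalent inverse branch $g$ on $V$ which maps $E$ to the tip. The domain $g(V)$ contains neither $0$ nor any $v_{\theta'}\ne v_\theta$, since $f^{t-1}$ maps these points into $S$. By Koebe's theorem, $g(V)$ contains a disk about $v_\theta$ of radius $cK$ times the diameter of the tip. This proves $(A_n)$.\hfill$\Box$

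\section{Proof of Theorem \ref{exist}}\label{pe}

Put $\beta=2\kappa/(\kappa+1)$ and $R_n=|H(i/Q_n)|$. For a loop $\gamma$, put $m(\gamma)=\min_\gamma|z|$.

\begin{prop}\label{growth}
If $\gamma$ is a pillar loop of level $n<N$ and parameter $a$, then
$$\log^+\frac{m(\gamma)}{R_n}\ge(\beta-o(1))(a-\log Q_n)-C .$$
\end{prop}

\begin{proof}
We measure lengths and areas in the metric $|dz|/|z|$. Put $R=\max(R_n,m(\gamma))$ and
$$\mathcal A=\{e^{-8}R_n<|z|<e^8R\}.$$
Let $\gamma'$ be a pillar loop of level $n$ and parameter at most $a$. By Proposition \ref{loops}$(i)$ it surrounds $0$ and $H(i/Q_n)$, and it is equal to $\gamma$ or inside $\gamma$. It therefore meets $\{R_n\le|z|\le R\}$. From such a point, follow $\gamma'$ until a continuous branch of $\log z$ first reaches distance $2\pi$ from its initial value. Call this arc $J$.

Let $l_1$ and $l_2$ be the lengths of the intersections of $J$ with the images of the inner and outer high parts. The rest of $J$ is covered by $O(L_n)$ boxes whose cores meet $J$. If $t_j$ are the diameters of the logarithms of these cores, then
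$$2\pi\le l_1+l_2+l_3,\qquad l_3=C\sum_j\min(1,t_j).$$
As in Lemma \ref{sep}, we have $l_3^2\ll L_nA_3$, where $A_3$ is the sum of the areas of these boxes within $\mathcal A$.

Let $F$ be $\log H$ or $\log\Psi$, and let $x$ lie on the corresponding high part. Consider the radial segment of length $w$ crossing the band from $x$. By Koebe's theorem, along this segment $|F'|$ varies by a factor $1+O(1/L_n)$ and $F$ varies by $O(1/L_n)$. The images of the segments issuing from $J$ thus sweep out subsets of $\mathcal A$. Let $A_1$ and $A_2$ be their areas. The Cauchy--Schwarz inequality and \eqref{table} give
$$l_1^2\le(1+o(1))\frac\pi{\sigma_n}A_1,\qquad l_2^2\le(1+o(1))\frac\pi{\kappa\sigma_n}A_2 .$$
Put $\vartheta=(\log Q_n)^{-1/2}$, so that $L_n/\vartheta=o(1/\sigma_n)$. A second application of Cauchy--Schwarz yields
\begin{equation}\label{cs}
4\pi^2\le(1+o(1))\frac\pi{\sigma_n}\Big(1+\frac1\kappa\Big)(A_1+A_2+\vartheta A_3).
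\end{equation}

The images of all the bands are disjoint. Indeed, those of the inner bands lie in $U$, and those of the outer bands lie outside $U$. Moreover the outer bands all lie over an interval of length at most $d$, because the ends belonging to $\Theta_{n+1}$ separate the two last blocks of pillars of level $n$. The boxes have bounded overlap. Hence the sum of $A_1+A_2+\vartheta A_3$ over all $\gamma'$ is at most
$$(1+O(\vartheta))\,2\pi\big(\log(R/R_n)+16\big).$$
There are at least $(a-\log Q_n-3)/\sigma_n$ loops $\gamma'$, and the result follows from \eqref{cs}.
\end{proof}

We now prove the theorem. The point $H(i/Q_{n+1})$ is outside the last pillar loop of level $n$, whose parameter is at least $\log Q_{n+1}-4$. Proposition \ref{growth} therefore gives
$$\log(R_{n+1}/R_n)\ge(\beta-o(1))\log(Q_{n+1}/Q_n)\qquad(n<N).$$
Also $R_1\gg1$, and $Q_{n+1}$ is bounded in terms of $Q_n$ by \eqref{scales}. Summing, we get $\log R_n\ge(\beta-o(1))\log Q_n-C$.

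Let $0<\eta<\beta$. Suppose $a_0\le a\le\frac12\log Q^*$, where $a_0$ is large in terms of $\eta$ and independent of $Q^*$. There is a pillar loop $\gamma$ of level less than $N$, with parameter in $[a,a+C]$, for which the lower bound in Proposition \ref{growth} is positive. It satisfies $\log m(\gamma)\ge(\beta-\eta)a$. By Proposition \ref{loops} and the maximum principle,
\begin{equation}\label{final}
\log M\big(e^{(\beta-\eta)a}\big)\le Ce^{b(a)},\qquad|H(ie^{-a-C-1})|\ge e^{(\beta-\eta)a}.
\end{equation}

Let $Q^*\to\infty$. By \eqref{final}, a subsequence of the polynomials converges locally uniformly to an entire function $f_\infty$ of order at most $\kappa/\beta=(\kappa+1)/2$. We may assume that the maps $h$ converge in $\D$ to a normalized univalent map $h_\infty$. Since $\lambda\to e(\alpha)$,
$$f_\infty(h_\infty(\zeta))=h_\infty(e(\alpha)\zeta)\qquad(\zeta\in\D).$$
By \eqref{final}, $h_\infty$ is unbounded. If $f_\infty$ were linear, $h_\infty$ would be the identity. If it were a nonlinear polynomial, its Siegel disk would be bounded. So $f_\infty$ is transcendental and realizes $\alpha$.

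Finally, $(B_1)$ and \eqref{scales} show that the critical values of all our polynomials lie in a fixed disk $D(T)$. Let $V$ be a disk disjoint from $D(T)$, and let $f_\infty(z)\in V$. The inverse branches of the polynomials on $V$ which send $f(z)$ to $z$ are univalent and omit $0$. By Koebe's theorem, a subsequence converges to an inverse branch of $f_\infty$ on $V$ whose image contains $z$. Hence $V$ contains no singular value of $f_\infty$.\hfill$\Box$

\section{Behaviour of $f^q$ on a domain of bounded orbits}\label{ret}

From now on, $f$ is any function of finite order $\rho$ realizing $\alpha$, and $\lambda=e(\alpha)$. Fix $\rho'>\max(\rho,1/2)$ and $0<\eta<1$. Put $s'=2\rho'-1$ and $B=3\rho'+3$.

Let $W(R,m)$ be the component containing $0$ of
$$\{z:|f^j(z)|<R\text{ for }0\le j\le m\}.$$
It is simply connected by the maximum principle. For large $R$ it contains a fixed disk $D(c)$ lying in the Siegel disk. Its Riemann map $\psi$, with $\psi(0)=0$ and $\psi'(0)>0$, therefore satisfies
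\begin{equation}\label{koebe}
\dist\big(\psi(\zeta),\partial W(R,m)\big)\asymp(1-|\zeta|)|\psi'(\zeta)|\gg(1-|\zeta|)^2 .
\end{equation}
In this section $q$ is a large denominator and $q^\eta\le R\le q^3$.

\subsection{Approximate linearization}

\begin{prop}\label{approx}
There is an integer $m$, with $q\le m\le q^{20B+1}$, such that the Riemann map of $W=W(R,m)$ satisfies
$$|f^j(\psi(\zeta))-\psi(\lambda^j\zeta)|\le q^{-10B}\qquad(0\le j\le q,\ |\zeta|\le1-q^{-B}).$$
\end{prop}

\begin{proof}
The conformal radii of the domains $W(R,m)$ decrease with $m$ and lie in $[c,R]$. So there is a multiple $m$ of $q$ in the stated range with $\psi'(0)\ge(1-\sigma)\psi_0'(0)$, where $\sigma=q^{1-20B}$ and $\psi_0$ is the Riemann map of $W(R,m-q)$.

For $j\le q$, the map $G_j=\psi_0^{-1}\circ f^j\circ\psi$ sends $\D$ into itself and fixes $0$. The function $1-G_j(\zeta)/(\lambda^j\zeta)$ has nonnegative real part, and its value at $0$ lies in $[0,\sigma]$. Hence $|G_j(\zeta)-\lambda^j\zeta|\le2\sigma/(1-|\zeta|)$. The difference to be estimated is $\psi_0(G_j(\zeta))-\psi_0(G_0(\lambda^j\zeta))$. By Cauchy's inequality it is $O(R\sigma q^{2B})$.
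\end{proof}

We keep this choice of $W$. Let $G$ be its Green function with pole at $0$, extended by zero. Put
$$\omega(q,R)=\max_{|z|=R/4}G(z),\qquad u(\zeta)=\log\frac{2R}{|f^q(\psi(\zeta))-\psi(\zeta)|}.$$
The function $u$ is positive and superharmonic in $\D$.

\subsection{Upper bound for the Green function}
We use the Carleman--Tsuji inequality \cite[Theorem III.67 and its corollary]{T} in the following form. Let $v\ge0$ be continuous and subharmonic in the plane. Suppose that it vanishes somewhere on each circle $|z|=r$ with $r_1\le r\le r_2$, where $r_2>4r_1$. If $\phi(r)$ is the angular measure of $\{v>0\}$ on that circle, then
$$\max_{|z|=r_1}v\ll\exp\Big(-\pi\int_{2r_1}^{r_2/2}\frac{dr}{r\phi(r)}\Big)\max_{|z|=r_2}v .$$

\begin{prop}\label{green}
We have $\omega(q,R)\le R^{-\rho'/s'+o(1)}$ as $q\to\infty$. If $f$ is a polynomial, then $\omega(q,R)=0$ for large $q$.
\end{prop}

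\begin{proof}
The polynomial case follows from $W\subset\{|f|<R\}$. Suppose that $f$ is transcendental and $\omega(q,R)>0$. Define $r_0$ by $M(r_0)=R^2$; then $r_0=R^{o(1)}$. Every circle of radius in $[r_0,R/4]$ meets both of the disjoint sets $W$ and $\{|f|>R\}$. Let $\phi_1(r)$ and $\phi_2(r)$ be their angular measures, and put
$$I_j=\pi\int_{2r_0}^{R/8}\frac{dr}{r\phi_j(r)},\qquad t=\log\frac R{16r_0}\sim\log R .$$
Applying the inequality to $G(1/z)$ and to $\log^+|f/R|$, we get
$$\omega(q,R)\ll e^{-I_1}\log R,\qquad I_2\le\rho'\log R+C .$$
Since $\phi_1+\phi_2\le2\pi$, the Cauchy--Schwarz inequality gives $t/I_1+t/I_2\le2$. Hence $t/I_1\le s'/\rho'+o(1)$.
\end{proof}

\subsection{Distance from $f^q$ to the identity}

\begin{prop}\label{key}
If $q$ is large and $\omega(q,R)\le1/(q\log q)$, then
$$\min_{|\zeta|=1-1/q}u(\zeta)\le R^{\rho'}q^{2\eta}.$$
\end{prop}

\begin{proof}
Suppose the contrary. Call a quantity \emph{negligible} if it is $O(\exp(-q^c))$ for some fixed $c>0$. Put $\delta=q^{-1-\eta}R^{-\rho'}$, so that $\delta\ge q^{1-B}$. By the minimum principle, $u\gg q^\eta$ on $\{|\zeta|\le1-\delta/2\}$. Thus $f^q(z)-z$ is negligible on the image $K$ of this disk under $\psi$.

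Let $P$ be the Taylor polynomial of $f$ of order $\lceil2(eR)^{\rho'}\rceil$. By Cauchy's inequalities on $|z|=eR$, the difference $f-P$ is negligible on $D(R)$. For $z\in K$ and $j\le q$, write
$$P^j(z)-f^j(z)=\sum_{k<j}\Big(f^{j-k-1}\big(P(P^k(z))\big)-f^{j-k-1}\big(f(P^k(z))\big)\Big).$$
By Proposition \ref{approx} and \eqref{koebe}, the points $f^k(z)$, $k\le q$, are at distance $\gg\delta^2$ from $\partial W$. Within distance $c\delta^2$ of them, the first $q$ iterates of $f$ have derivative $O(R/\delta^2)$. Induction on $j$ therefore gives $|P^j-f^j|\ll qR\delta^{-2}\sup_{D(R)}|f-P|$ on $K$. This is negligible.

\smallskip
\emph{Choice of a point.} Take $\lfloor1/\delta\rfloor$ equally spaced points $\zeta$ on $|\zeta|=1-\delta$. The disks $D(\zeta,\delta/2)$ are disjoint. Put $x=\psi(\zeta)$ and $\ell=\dist(x,\partial W)$. The disks $D(x,c\ell)$ are then disjoint and contained in $K$. We discard three kinds of points.

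$\bullet$ Those with $|\psi(\lambda^j\zeta)|\ge R/2$ for some $j\le q$. Apply Jensen's formula to $\psi-w$ and average over $|w|=R/4$. This shows that the circular means of the subharmonic function $\log^+(4|\psi|/R)$ are at most $\omega(q,R)$. By the submean inequality, there are $O(q\,\omega(q,R)/\delta)$ such points.

$\bullet$ Those with $\delta|\psi'(\lambda^j\zeta)|\ge R/\log q$ for some $j\le q$. As $W$ has area at most $\pi R^2$, there are $O(q\log^2q)$ of them.

$\bullet$ Those for which $D(x,8\ell)$ contains a critical value of $P^q$. There are $O(qR^{\rho'})$ critical values. The numbers $\ell$ fall into $O(\log q)$ dyadic ranges, and within each range the disks $D(x,8\ell)$ have bounded overlap. So there are $O(qR^{\rho'}\log q)$ such points.

Each count is $o(1/\delta)$. Fix a point $\zeta$ which remains.

\smallskip
\emph{Extension beyond $\partial W$.} Since $P^q(z)-z$ is negligible on $D(x,c\ell)$, there is an inverse branch $g_0$ of $P^q$ with $g_0(z)-z$ negligible on $D(x,c\ell/2)$. It extends univalently to $D(x,8\ell)$. By Koebe's theorem and the three circles theorem, $g_0(z)-z$ is negligible on $D(x,4\ell)$.

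The maps $g_j=P^j\circ g_0$, $0\le j\le q$, are univalent on $D(x,8\ell)$, and $g_q$ is the identity. Proposition \ref{approx} and Cauchy's inequality give
$$|g_j(x)|\le R/2+1,\qquad\delta^2\ll\ell|g_j'(x)|\asymp\delta|\psi'(\lambda^j\zeta)|\le R/\log q .$$
Hence $g_j(D(x,4\ell))\subset D(R)$. If $w\in D(x,3\ell)$ and $j<q$, it follows that $f(g_j(w))-g_{j+1}(w)$ is negligible. By the lower bound on the derivative, $f(g_j(w))=g_{j+1}(w')$ with $w'-w$ negligible. Likewise $g_q(w)=g_0(w')$ with $w'-w$ negligible.

Start from any point of $D(x,2\ell)$ and follow its orbit under $f$ in these coordinates. Since $m\le q^{20B+1}$, the total displacement of $w$ during $m$ steps is negligible. The first $m$ iterates thus remain in $D(R)$. So $D(x,2\ell)\subset W$, which contradicts the definition of $\ell$.
\end{proof}

\section{Proof of Theorem \ref{nec}}\label{pn}

We take $\rho'$ close to $\max(\rho,1/2)$, and then $\eta$ small, in terms of $\eps$.

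\subsection{Point $(i)$}
By linearizability and \eqref{cf1}, we have $|f^q(z)-z|\ll1/q^+$ on $D(c)$. Schwarz's lemma then gives $u\ge\log q^+$ on $|\zeta|\le c/R$. By the minimum principle, $u\gg(\log q^+)/(q\log q)$ on $|\zeta|=1-1/q$. Proposition \ref{key} shows that, for large $q$,
\begin{equation}\label{impl}
\omega(q,R)\le\frac1{q\log q}\quad\Longrightarrow\quad\log q^+\le q^{1+3\eta}R^{\rho'}.
\end{equation}
By Proposition \ref{green}, the hypothesis holds for
\begin{equation}\label{choice}
R=q^{s'/\rho'+\eta}.
\end{equation}
Thus $\log q^+\le q^{1+s'+(3+\rho')\eta}$, which proves $(i)$.

\subsection{Point $(ii)$}
Put $q=q_k$ and $Q=q_{k+1}$, and suppose $\kappa_{k+1}>1+\eps$. We may assume $\log Q\ge q^\eps$. Let $R$ be given by \eqref{choice}, so that $R=Q^{o(1)}$. We keep $W$, $\psi$ and $u$ for the pair $(q,R)$. Let $\widetilde W$ and $\widetilde\psi$ correspond to the pair $(Q,Q^\eta)$.

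The conclusion of \eqref{impl} fails for the latter pair, so $\omega(Q,Q^\eta)>1/(Q\log Q)$. In particular $f$ is transcendental. Moreover $\widetilde W$ contains a point $z_1$ of modulus $Q^\eta/4$ at hyperbolic distance at most $(1+o(1))\log Q$ from $0$, the curvature being $-1$.

As in the proof of Proposition \ref{green}, some point of modulus $r_0=Q^{o(1)}$ lies outside $\widetilde W$. The hyperbolic density of $\widetilde W$ is therefore at least $1/(2|z|+2r_0)$. Follow the geodesic from $0$ to $z_1$, and let $\Gamma$ be its part up to the first point of modulus $R$. The remaining part has length at least $(\eta/2-o(1))\log Q$. Consequently $1-|\zeta|\ge Q^{-1+\eta/3}$ on $\widetilde\psi^{-1}(\Gamma)$.

Since $|\lambda^q-1|\ll1/Q$, Koebe's theorem gives
$$|\widetilde\psi(\lambda^q\zeta)-\widetilde\psi(\zeta)|\ll(R+r_0)Q^{-\eta/3}$$
at these points. By Proposition \ref{approx},
\begin{equation}\label{small}
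|f^q(z)-z|\le Q^{-\eta/4}\qquad(z\in\Gamma).
\end{equation}

The arc $\Gamma$ leaves $W$. Let $\Gamma_0$ be its part up to the first point $\psi(\zeta_0)$ with $|\zeta_0|=1-1/q$. By Proposition \ref{approx}, for $j<q$ the curve $f^j(\Gamma_0)$ lies in $W$, and its preimage under $\psi$ joins $0$ to a point within $q^{-2}$ of $\lambda^j\zeta_0$. For $z\in\Gamma_0$, Cauchy's inequality, \eqref{koebe} and \eqref{small} give
$$|f^q(f^j(z))-f^j(z)|=|f^j(f^q(z))-f^j(z)|\ll Rq^2Q^{-\eta/4}.$$
Hence $u\ge(\eta/5)\log Q$ on these $q$ curves in $\D$.

By \eqref{cf2}, every point of the circle $|\zeta|=1-1/q$ is at bounded hyperbolic distance from one of the curves. Each curve has hyperbolic diameter at least $1$. By Beurling's projection theorem \cite[Theorem III.9.2]{GM} and Harnack's inequality, the harmonic measure of that curve from that point is bounded below. So $u\gg\log Q$ on the whole circle. Proposition \ref{key} now gives
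$$\log Q\ll R^{\rho'}q^{2\eta}=q^{s'+(2+\rho')\eta},$$
whence $\kappa_k\le s+\eps$ for large $k$.\hfill$\Box$

\subsection{Proof of Theorem \ref{main}}
If $\kappa_k\to\kappa>1$, the second alternative in Theorem \ref{nec}$(ii)$ fails for small $\eps$ and large $k$. Any function of order $\rho$ realizing $\alpha$ thus satisfies $\kappa\le2\rho-1$. Theorem \ref{exist} provides one for which equality holds.\hfill$\Box$

\section{Questions}\label{qu}

The least order remains to be found when $(\kappa_k)$ oscillates. If the large values of $\kappa_k$ are sufficiently isolated, point $(ii)$ of Theorem \ref{nec} gives no information. Is the lower bound $\kappa(\alpha)/2$ then attained?

A related problem is to find the order at which the Brjuno condition ceases to be necessary. It is at least $1/2$ by \cite[Theorem 1.2]{G2}, and at most $1$ by Theorem \ref{exist}.

Finally, the Siegel disks constructed here are unbounded. We do not know whether a bounded Siegel disk of an entire function of finite order must have a Brjuno rotation number.

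\end{document}
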